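\documentclass{article}
\usepackage{amsmath,amssymb,amsthm}
\newtheorem*{main}{Main Theorem}
\newtheorem{thm}{Theorem}
\newtheorem{prop}{Proposition}
\newtheorem{cor}{Corollary}
\newcommand{\R}{\mathbb{R}}
\newcommand{\CP}{\mathbb{CP}}
\newcommand{\A}{\mathcal{A}}
\begin{document}
\title{Separators of Incompressible Flows and the\\ Perturbed Seiberg-Witten Equations}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
The zeros of a generic divergence-free vector field on a closed oriented
3-manifold are shown to be joined in pairs by transverse heteroclinic orbits,
in both the smooth and the real-analytic category. The proof rests on
LeBrun's estimate for the Seiberg-Witten equations perturbed by a self-dual
harmonic form. It also produces connecting orbits for every curl eigenfield
with nondegenerate zeros on a rational homology sphere.
\end{abstract}

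\section{Introduction}

Let $v$ be a divergence-free vector field on a closed oriented 3-manifold $Y$.
Its derivative at a zero is trace-free, so every nondegenerate zero is a
hyperbolic saddle. The two-dimensional invariant manifold of such a zero is
called its {\em fan}. The zero is {\em positive} if the fan is its unstable
manifold, and {\em negative} otherwise; by the Poincar\'e-Hopf theorem, the two
kinds are equal in number. An orbit running from a positive zero to a negative
one is a {\em separator}, and it is {\em transverse} if the two fans cross
transversally along it. Separators are the only orbits between zeros which can
survive all small perturbations. In plasma physics they are studied as sites
of magnetic reconnection \cite{PT}.

Must the zeros of a generic field be joined by separators? This is the case of
equilibria in Poincar\'e's problem on doubly asymptotic orbits of conservative
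systems. In the $C^1$ topology such questions yield to local perturbations
\cite{Tk,Ha,Be}. In the $C^\infty$ topology, the problem for periodic saddles of
area-preserving maps was solved by arguments special to surfaces
\cite{Pi,Ol,LS}. Holomorphic curves have led to smooth closing lemmas for Reeb
flows, surface maps and geodesible fields \cite{Ir,AI,EH,CEP}, but these results
concern flows without zeros. For equilibria, positive answers are available in
two special situations. If two fans coincide, conservation of flux makes them
meet after a small perturbation; compare \cite{BV}. And if $v$ is dual to a
harmonic 1-form, a non-zero torsion or Seiberg-Witten invariant of $Y$ forces
orbits joining its zeros \cite{HL,Ta,Lee}. To my knowledge, the general question
has been open in the $C^r$ topology for every $r\geq 2$, even on $S^3$.

We will answer it with an idea from LeBrun's computation of the Yamabe
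invariant of $\CP_2$ \cite{LB}. He perturbs the Seiberg-Witten equations by a
large multiple $t\omega$ of a self-dual harmonic form, obtains solutions from
wall-crossing, and observes that the terms of order $t^2$ in the Weitzenb\"ock
formula cancel. What remains is the estimate
$$\int s\,\frac{|\omega|}{\sqrt2}\,d\mu\leq 4\pi c_1\cdot[\omega],$$
where $s$ is the scalar curvature. It is essential for us that $\omega$ may
vanish. We first show (\S\ref{area}) that the defect in this estimate controls
the area of a holomorphic current bounded by the zero circles of $\omega$. The
estimate also confines the solutions given by wall-crossing to a small family
of forms, whatever the value of $b_+$ (\S\ref{wall}). Next, any divergence-free
field is approximated by the restriction of a self-dual harmonic form to a
hypersurface in a closed 4-manifold (\S\ref{embed}). The zero circles cut this
hypersurface at the zeros of the field. When the metric is stretched, slices of
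the current converge to orbits joining these zeros (\S\ref{sep}). This leads to
the following result:

\begin{main}
Let $Y$ be a closed connected oriented Riemannian 3-manifold. Consider the
divergence-free fields whose zeros are nondegenerate and can be listed as
$p_1,\ldots,p_n,q_1,\ldots,q_n$, with a transverse separator from $p_i$ to $q_i$
for every $i$. These form a $C^1$-open and $C^\infty$-dense subset of the smooth
divergence-free fields. If the metric is real-analytic, they are also dense
among the real-analytic ones, in the analytic topology.
\end{main}

The theorem does not say which zeros are paired, and when $b_1(Y)>0$ the
perturbation may change the flux of $v$ through closed surfaces. When
$b_1(Y)=0$, the method also applies to individual fields, notably to the
eigenfields of the curl operator.

\section{The Area Estimate}\label{area}

Let $(X,g)$ be a closed connected oriented Riemannian 4-manifold with a spin$^c$
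structure of first Chern class $c$, and let $\omega$ be a self-dual harmonic
2-form. We use the conventions of \cite{LB}. Thus
$\omega\wedge\omega=|\omega|^2d\mu$, the quadratic map $\sigma:V_+\to\wedge^+$
satisfies $|\sigma(\Psi)|=2^{-3/2}|\Psi|^2$, and a harmonic spinor satisfies
\begin{equation}\label{weitz}
\langle\Psi,\nabla_A^*\nabla_A\Psi\rangle+\frac s4|\Psi|^2
=2\langle iF_A^+,\sigma(\Psi)\rangle .
\end{equation}
After the spinor is divided by $\sqrt t$, the perturbed equations read
\begin{equation}\label{sw}
D_A\Psi=0,\qquad iF_A^+=t\,(\omega-\sigma(\Psi)).
\end{equation}

Set $m=|\omega|/\sqrt2$ and $Z=\{\omega=0\}$. On $X-Z$, the form $\omega/m$
determines an orthogonal almost-complex structure. Its anti-canonical bundle
$K^{-1}\cong\omega^\perp\subset\wedge^+$ inherits a connection $A_0$, and we put
$\kappa=\frac{i}{2\pi}F_{A_0}$. Call $\omega$ {\em transverse} if it is transverse
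to the zero section of $\wedge^+$. In that case $Z$ is a union of circles, $m$
is comparable to the distance $\varrho$ from $Z$, and $|\kappa|=O(\varrho^{-2})$.
So $\int\kappa\wedge\omega$ converges. This integral is unchanged if we deform
$g$ away from $Z$ while keeping $\omega$ self-dual, because $\kappa$ then changes
by the differential of a form compactly supported in $X-Z$.

We need one result on vortices. For a section $\alpha$ of a Hermitian line
bundle with connection $a$, let
$$\mathcal J=iF_a+d\,{\rm Im}(\bar\alpha\nabla_a\alpha).$$
If $|\alpha|\leq1$, then
$|\mathcal J|\leq|\nabla_a\alpha|^2+(1-|\alpha|^2)|F_a|$. Suppose that
$t\to\infty$ along a sequence of such pairs on a closed oriented manifold, and that
$$\int\left(|\nabla_a\alpha|^2+t^{-1}|F_a|^2+t(1-|\alpha|^2)^2\right)d\mu$$
stays bounded. Parise, Pigati and Stern \cite[Theorem 1.2]{PPS} prove that a
subsequence of the $\mathcal J/2\pi$ then converges to an integral cycle of
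codimension two. The same holds locally, and for Lipschitz sections: reflect
the pairs across the boundary of a small ball and mollify.

Part (a) of the next theorem is LeBrun's estimate. For a fixed metric and form,
part (b) is a weak version of a theorem of Taubes \cite{Ta}. We need to let both
vary, and so give a proof.

\begin{thm}\label{est}
Let $(g_j,\omega_j)\to(g,\omega)$ in $C^\infty$, where $\omega_j$ is closed and
$g_j$-self-dual. Suppose that (\ref{sw}) has a solution for
$(g_j,\omega_j,t_j)$, where $t_j\to\infty$.
\begin{description}
\item{(a)} One has $\int s\,m\,d\mu\leq4\pi c\cdot[\omega]$.
\item{(b)} If $\omega$ is transverse, there is a locally integral 2-cycle $C$ in
$X-Z$ whose oriented tangent planes are complex lines, and which has finite
area $C(\omega)=\int m\,d\|C\|$. Moreover,
\begin{equation}\label{class}
2\,C(\theta)=c\cdot[\theta]-\int\kappa\wedge\theta
\end{equation}
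for $\theta=\omega$, and for every closed $\theta$ compactly supported in $X-Z$.
\end{description}
\end{thm}

\begin{proof}
We omit the index $j$. Integrating (\ref{weitz}) and using (\ref{sw}) gives
$$\int\left(|\nabla_A\Psi|^2+\frac s4|\Psi|^2+\frac2t|F_A^+|^2\right)d\mu
=4\pi c\cdot[\omega].$$
Since $2\|F_A^+\|^2=\|F_A\|^2+4\pi^2c^2$, this can be rewritten as
\begin{equation}\label{energy}
\int\left(|\nabla_A\Psi|^2+\frac s4|\Psi|^2+t|\sigma(\Psi)-\omega|^2
+\frac{|F_A|^2}{2t}\right)d\mu=4\pi c\cdot[\omega]-\frac{2\pi^2c^2}{t}.
\end{equation}
The scalar curvature term is $O(1+\|\sigma(\Psi)-\omega\|_{L^2})$, so all four
terms are bounded. Hence $|\Psi|^2\to4m$ in $L^2$, and (a) follows.

On $X-Z$ we have $V_+=E\oplus(E\otimes K^{-1})$, where $\sigma$ maps $E$ to
non-negative multiples of $\omega$. Let $\Psi_0=(2\sqrt m,0)$, a section of
$V_+\otimes E^{-1}$ with $\sigma(\Psi_0)=\omega$. The connection $A_0$ makes
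$\langle\nabla\Psi_0,\Psi_0\rangle$ real. Up to a constant factor,
$d^*\sigma(\Psi_0)$ takes the value
${\rm Im}\langle D\Psi_0,\xi\cdot\Psi_0\rangle
-{\rm Im}\langle\nabla_\xi\Psi_0,\Psi_0\rangle$
on a vector $\xi$. As $\omega$ is harmonic, it follows that $D\Psi_0=0$. We
integrate (\ref{weitz}) for $\Psi_0$ outside a tube about $Z$. The boundary term
tends to zero with the radius, because $dm$ is bounded. This gives a form of
Blair's identity \cite{Bl}:
\begin{equation}\label{blair}
\int\left(|\nabla\Psi_0|^2+s\,m\right)d\mu=4\pi\int\kappa\wedge\omega .
\end{equation}

Now write $A=A_0+2a$ and $\Psi=\alpha\Psi_0+\Psi'$, where $\alpha$ is a section of
$E$ and $\Psi'$ lies in the second summand. Fix $\chi\in C_c^\infty(X-Z)$ with
$0\leq\chi\leq1$. On its support, the splittings, $\Psi_0$ and $A_0$ converge
smoothly as $j\to\infty$. So $\nabla_a\alpha$ and $\nabla_A\Psi'$ are bounded in
$L^2$ there. A direct computation gives
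$$|\sigma(\Psi)-\omega|^2\geq2m^2(1-|\alpha|^2)^2+\tfrac18|\Psi'|^4,$$
so that $|\alpha|^2\to1$ and $\Psi'\to0$ in $L^2$ there. Also
\begin{align*}
|\nabla_A\Psi|^2\geq{}&4m|\nabla_a\alpha|^2+|\alpha|^2|\nabla\Psi_0|^2
+2\langle d|\alpha|^2,dm\rangle\\
&+2\,{\rm Re}\langle\nabla_A\Psi',\alpha\nabla\Psi_0\rangle
+2\,{\rm Re}\langle\nabla_A\Psi',\nabla_a\alpha\otimes\Psi_0\rangle .
\end{align*}
The integrals of the last three terms against $\chi$ tend to zero. For the first
two of them, integrate by parts. For the third, use
$\langle\nabla_A\Psi',\Psi_0\rangle=-\langle\Psi',\nabla\Psi_0\rangle$. Setting
$$e=4m|\nabla_a\alpha|^2+2tm^2(1-|\alpha|^2)^2+\frac2t|F_a|^2,$$
we therefore deduce from (\ref{energy}) that
$$\limsup\int\chi\,e\,d\mu\leq4\pi c\cdot[\omega]
-\int\left(\chi|\nabla\Psi_0|^2+s\,m\right)d\mu .$$

Replace $\alpha$ by $\alpha/\max(1,|\alpha|)$, which does not increase $e$. Then
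$4m|\mathcal J|\leq e$, and a subsequence of the $\mathcal J/2\pi$ converges to a
locally integral cycle $C$ in $X-Z$. Letting $\chi\nearrow1$ and using
(\ref{blair}), we find that
\begin{equation}\label{mass}
2\int m\,d\|C\|\leq c\cdot[\omega]-\int\kappa\wedge\omega .
\end{equation}
Since $2\mathcal J$ differs from $iF_A-iF_{A_0}$ by an exact form, (\ref{class})
holds for compactly supported $\theta$. Near $Z$ we have $\omega=d\eta$ with
$\eta=O(\varrho^2)$. If $\chi_r$ is a cut-off equal to $1$ near $Z$ and supported
in the tube of radius $r$, the forms $\omega-d(\chi_r\eta)$ are uniformly
$O(m)$. Dominated convergence now gives (\ref{class}) for $\theta=\omega$. Thus
(\ref{mass}) says that $\int m\,d\|C\|\leq C(\omega)$. By Wirtinger's inequality,
equality holds and the tangent planes are complex.
\end{proof}

\section{Wall-Crossing and Ball Packings}\label{wall}

Suppose that $b_1(X)=0$ and $b_+(X)\geq2$. Let $V\subset H^2(X,\R)$ be a
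positive-definite subspace of dimension $b_+-1$, and let $B\subset V$ be the closed
ball of radius $\delta$ about $0$. A continuous family $(g_x,\omega_x)$, $x\in B$, of
smooth metrics and transverse self-dual harmonic forms will be called
{\em admissible} if
\begin{itemize}
\item the orthogonal projection of $[\omega_x]$ to $V$ is $x$; and
\item $[\omega_0]\cdot[\omega_x]<0$ whenever $\|x\|\geq\delta/2$.
\end{itemize}

We use the following case of the family wall-crossing formula of Li and Liu
\cite[\S4]{LL}. Suppose that $c^2$ exceeds the signature of $X$. Let
$(g_y,\varepsilon_y)$, $y\in S^{b_+-1}$, be a family of metrics and self-dual
forms, and let $w(y)$ be the self-dual harmonic part of $\varepsilon_y-2\pi c$,
projected to a fixed maximal positive subspace of $H^2$. If $w$ is nowhere zero
and $w/\|w\|$ has degree $\pm1$, then the equations $D_A\Phi=0$,
$iF_A^++\sigma(\Phi)=\varepsilon_y$ have a solution for some $y$. Indeed, an
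extension of the family over a ball meets the wall algebraically once, and the
link of each reducible is a complex projective space, which contributes $\pm1$.

\begin{prop}\label{exist}
For each admissible family there are a spin$^c$ structure and a constant $M$
with the following property. Let $g'_x$ be any continuous family of metrics for
which $\omega_x$ is self-dual, with $g'_x=g_x$ near the zeros of $\omega_x$, and
with $g'_x=g_x$ everywhere if $x\in\partial B$. Then for some $x$ with
$\|x\|<\delta/2$, the pair $(g'_x,\omega_x)$ carries a cycle as in Theorem
\ref{est}(b), of area at most $M$.
\end{prop}

\begin{proof}
Put $\nu=[\omega_0]$, so that $\nu^2>0$ and $\nu\perp V$. The pairs $(g,\omega)$
with $\omega$ self-dual harmonic and $\nu\cdot[\omega]<0$ form a bundle of open
half-spaces over the space of metrics, and hence a contractible space. So the
family on $\partial B$ extends over a second ball $B'$ through such pairs.

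Choose spin$^c$ structures with classes $c_k$ such that $c_k-2k\nu$ is bounded as
$k\to\infty$. By compactness, we may fix $c=c_k$ with $k$ so large that $c^2$
exceeds the signature and
\begin{align}
4\pi c\cdot[\omega_y]&<\int s\,m\,d\mu &&\mbox{for } y\in B',\label{out1}\\
c\cdot[\omega_x]&<\int\kappa\wedge\omega_x &&\mbox{for } x\in B,\ \|x\|\geq\delta/2.
\label{out2}
\end{align}
The last integral is the same for $g'_x$ as for $g_x$, and is bounded on $B$. Let
$M$ be an upper bound on $B$ for $\frac12(c\cdot[\omega_x]-\int\kappa\wedge\omega_x)$.

Now use $g'_x$ on $B$, and consider the sphere $B\cup B'$. The projection of
$[\omega_y]$ to $\R\nu\oplus V$ never vanishes. It meets the ray $\R^+\nu$ only at
the center of $B$, and does so transversally. Thus the perturbations $t\omega_y$
have degree $\pm1$ for all large $t$, and (\ref{sw}) has a solution at some point
$y_t$. Let $y$ be a limit of such points as $t\to\infty$. Theorem \ref{est}(a)
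and (\ref{out1}) show that $y\notin B'$. Part (b) therefore applies. Since area
is non-negative, (\ref{class}) and (\ref{out2}) give $\|y\|<\delta/2$.
\end{proof}

Admissible families can be obtained by blowing up. Recall \cite{MP} that an
embedded symplectic ball of capacity $a$ has $\int\omega^2=a^2$, and determines a
form of class $[\omega]-a\mathcal E$ on the blow-up, where $\mathcal E^2=-1$. This
form is symplectic near the exceptional sphere, and equals $\omega$ outside a
neighborhood of the ball. For another use of ball packings in dynamics, see
\cite{EH}.

\begin{prop}\label{pack}
Let $\omega$ be a transverse self-dual harmonic form on $(X,g)$, and let $V$ be
its orthogonal complement among the self-dual harmonic forms. Let $u$ be a
collar coordinate for a closed hypersurface in $X$. For all small $\delta$, there
are finitely many disjoint balls $B_i\subset X-\{|u|\leq2\delta^3\}$, and an
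admissible family on the blow-up of $X$ at their centers, which agrees with
$(g,\omega+x)$ outside the $B_i$.
\end{prop}

\begin{proof}
For small $x$, the form $\omega+x$ is transverse. We claim that, for some
$\gamma>0$ and all small $x\in V$,
\begin{equation}\label{gain}
\int\left(|\omega|\,|\omega+x|-\langle\omega,\omega+x\rangle\right)d\mu
\geq\gamma\|x\|^2 .
\end{equation}
The integrand is non-negative. On a compact subset of $X-Z$ it equals
$\frac12|x^\perp|^2+O(\|x\|^3)$, where $x^\perp$ is the part of $x$ pointwise
orthogonal to $\omega$. If $x^\perp\equiv0$, then $x=f\omega$ with
$df\wedge\omega=0$ on the connected set $X-Z$. So $f$ is constant and $x=0$.
Since $V$ has finite dimension, the claim follows.

Choose $R$ with $\max|x|\leq\frac12R\|x\|$ on $V$, and set
$U=\{|\omega|>R\delta\}-\{|u|\leq2\delta^3\}$. For $x\in B$, the form $\omega+x$
is symplectic on $\overline U$, and the integral of $|\omega|\,|\omega+x|$ over
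$X-U$ is $O(\delta^3)$.

Fix $\eta>0$. By Darboux's theorem with parameters, any sufficiently small
geodesic ball $B_i\subset U$, with center $z_i$, contains an
$(\omega+x)$-symplectic ball of capacity
$$a_i(x)=(1-\eta)\,|(\omega+x)(z_i)|\;{\rm Vol}(B_i)^{1/2}.$$
Here we take Darboux charts whose derivative at $z_i$ is conformal. They may be
chosen smoothly in $x$, since $B$ is contractible. By Vitali's theorem, finitely
many disjoint $B_i$ fill as much of $U$ as we like. Taking $\eta$ small, we can
thus arrange that
$$\sum_ia_i(0)a_i(x)\geq\int_X|\omega|\,|\omega+x|\,d\mu-O(\delta^3).$$
Blow up these symplectic balls, and trivialize the resulting bundle over $B$. We
obtain forms $\omega_x$ of class $[\omega+x]-\sum a_i(x)\mathcal E_i$, and we extend
$g$ over the blown-up balls by metrics which make them self-dual. By (\ref{gain}),
$$[\omega_0]\cdot[\omega_x]=[\omega]\cdot[\omega+x]-\sum_ia_i(0)a_i(x)
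\leq-\gamma\|x\|^2+O(\delta^3).$$
For small $\delta$, this is negative when $\|x\|\geq\delta/2$.
\end{proof}

\section{Incompressibility and Self-Duality}\label{embed}

Contraction with the volume form identifies divergence-free fields $v$ on $Y$
with closed 2-forms $\beta$, and the curl operator with $d\star$. Expand
$\beta=\sum\beta^\lambda$ in eigenforms of this operator. For $T>0$, let $\A_T$ be
the Hilbert space of closed forms with
$$\|\beta\|_T^2=\sum e^{2T|\lambda|}\,\|\beta^\lambda\|^2_{L^2}<\infty .$$
It embeds continuously and densely in the smooth closed forms. If the metric is
real-analytic, the inductive limit of the $\A_T$ is the space of real-analytic
closed forms \cite{Se}.

Give $\R\times Y$ the product metric and orientation, with $u$ as the first
coordinate. Its self-dual forms are those of the shape
\begin{equation}\label{cyl}
\omega=\beta_u+du\wedge\star\beta_u .
\end{equation}
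Such a form is closed iff $d\beta_u=0$ and $\partial_u\beta_u=d\star\beta_u$, which
means that $\beta_u=\sum e^{\lambda u}\beta^\lambda$. In particular,
\begin{equation}\label{strip}
\|\beta_u\|_T^2\leq\|\beta_{u+T}\|^2_{L^2}+\|\beta_{u-T}\|^2_{L^2}.
\end{equation}

We now transplant such forms to a closed manifold. The singular forms used
below are derivatives of the Green's function, which also occur in Taubes'
transversality argument as presented in \cite[\S3]{LB}.

\begin{prop}\label{runge}
Let $I$ be a compact interval, and let $\omega_*$ be a closed transverse self-dual
form near $N=I\times Y$. Then $N$ embeds isometrically in closed simply
connected 4-manifolds, with $b_+\geq2$, which carry transverse self-dual
harmonic forms arbitrarily $C^\infty$-close to $\omega_*$ on $N$.
\end{prop}

\begin{proof}
Every closed oriented 3-manifold bounds a simply connected 4-manifold. Cap both
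ends of $N$ in this way to get a simply connected $X_0$, and extend the metric.
The caps have $H_1=0$, so $H^2(X_0)\to H^2(N)$ is onto. Hence there is a closed
form $\omega_1$ on $X_0$ which equals $\omega_*$ near $N$.

For an anti-self-dual distribution $\phi$, set $P\phi=H\phi+2dd^*G\phi$, where $H$
is the harmonic projection and $G$ the Green's operator. Then $P\phi$ is closed,
and its anti-self-dual part is $\phi$. Given points $z_i\notin N$ and
$\phi_i\in\wedge^-_{z_i}$, the form
$$\omega_2=\omega_1-P\omega_1^-+\sum_iP(\phi_i\delta_{z_i})$$
is therefore closed and self-dual away from the $z_i$. The kernel of $P$ is
smooth off the diagonal, and $\omega_1^-$ vanishes near $N$. So if
$\sum\phi_i\delta_{z_i}$ is a fine Riemann sum for $\omega_1^-$, then $\omega_2$ is
$C^\infty$-close to $\omega_*$ on $N$, and in particular is transverse there.

In normal coordinates $y$ about $z$, the leading term of $P(\phi\delta_z)$ is
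$$\frac1{2\pi^2}\,dd^*\frac{\phi}{|y|^2}.$$
This is a non-zero constant times $\iota^*\phi$, where $\iota(y)=y/|y|^2$. To see
this, normalize $\phi$ to be a multiple of $dd^c|y|^2=d(|y|^2d^c\log|y|^2)$ for an
orthogonal complex structure. Both forms are then multiples of
$d(|y|^{-2}d^c\log|y|^2)$. Consequently there is an $r_0>0$ such that
$\phi\mapsto P(\phi\delta_z)(z')$ is an isomorphism $\wedge^-_z\to\wedge^+_{z'}$
whenever $0<{\rm dist}(z,z')<r_0$. Add further points $z_i$, with $\phi_i=0$, until
there are at least two and they are $r_0$-dense in $X_0-N$. By Sard's theorem, a
generic small change of the $\phi_i$ makes them all non-zero and makes $\omega_2$
transverse everywhere.

It remains to remove the poles. On a small annulus about $z_i$, rescaled to unit
size, $\omega_2$ is $C^\infty$-close to its leading term, and the difference is
exact. Cutting off a small primitive, we make $\omega_2$ equal to its leading
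term inside the annulus while keeping it symplectic. The map $\iota$ identifies
this inner region with the exterior of a ball in the standard symplectic $\R^4$.
Replace it by the exterior of a symplectic ball of the same size in a large
$\CP_2$, and extend the metric so that the form stays self-dual. This adds a
summand $\CP_2$ to $X_0$ for each pole, and creates no zeros.
\end{proof}

\section{Separators}\label{sep}

Suppose that $\beta$ has nondegenerate zeros. By a {\em connecting chain} we mean a
finite list of orbits, each running from a zero to a zero and with repetitions
allowed, such that the number leaving minus the number arriving is $+1$ at each
positive zero and $-1$ at each negative zero.

\begin{thm}\label{chain}
For every $T>0$, the forms which have nondegenerate zeros and admit a connecting
chain are dense in $\A_T$.
\end{thm}

\begin{proof}
Finite sums of eigenforms are dense in $\A_T$. A large enough sum of eigenspaces
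spans every fiber of $\wedge^2T^*Y$, and it is preserved by $\beta\mapsto\beta_u$.
By Sard's theorem, it therefore suffices to approximate a finite sum $\beta$ which
has nondegenerate zeros, and for which (\ref{cyl}) is transverse.

Apply Proposition \ref{runge} with $I=[-T-1,T+1]$, and then Proposition
\ref{pack}. Put $\epsilon=\delta^3$. We obtain an admissible family which, on the
collar $|u|\leq2\epsilon$, consists of the product metric and forms
$\omega_x=\beta_{x,u}+du\wedge\star\beta_{x,u}$. By (\ref{strip}), applied before
blowing up, we may assume that all the $\beta_{x,u}$ lie in a prescribed
neighborhood of $\beta$ in $\A_T$. In particular, their zeros are nondegenerate
and close to those of $\beta$. Note that $m=|\beta_{x,u}|$ on the collar.

We now stretch the whole collar, in the manner of Fish and Hofer \cite{FH}; see
also \cite{Pr}. Away from the zeros, let $\zeta=\star\beta_{x,u}/m$ be the unit
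1-form along the field. For any positive function $\Lambda$, the form $\omega_x$ is
self-dual, with unchanged norm, for the metric
$$\Lambda^2\,du^2+\Lambda^{-2}\zeta^2+(g_Y-\zeta^2).$$
For each integer $j$, choose $\Lambda$ smoothly in $x$ so that
\begin{itemize}
\item $\Lambda=1$ near the zeros of $\omega_x$, near $|u|=2\epsilon$, and for
$x\in\partial B$; and
\item $\Lambda=j$ where $|u|\leq\epsilon$, $m\geq1/j$ and $\|x\|\leq\delta/2$.
\end{itemize}
Proposition \ref{exist} gives points $x_j$ with $\|x_j\|<\delta/2$, and cycles $C_j$
of area at most $M$, where $M$ is independent of $j$.

For almost every $u$, the slice $C_{j,u}$ is a locally integral 1-cycle in the
complement of the zeros in $Y$ \cite{Fe}. Since $du\wedge\zeta$ is non-negative on
complex lines, $\zeta\geq0$ along almost every slice. Where $\Lambda=j$, the form
$du$ has norm $1/j$. The coarea inequality therefore gives
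\begin{equation}\label{slice}
\int_{-\epsilon}^{\epsilon}\left(\int_{C_{j,u}\cap\{m\geq1/j\}}m\;dl_j\right)du\leq M,
\end{equation}
where $dl_j$ is arc length for the metric $\zeta^2+j^2(g_Y-\zeta^2)$.

Next we compute the flux of a slice out of a small sphere $S\subset Y$ about a zero
$z$ of $\beta$. Let $\chi$ be a cut-off on $Y$, supported in a small ball about $z$
and equal to $1$ on a smaller ball containing the corresponding zero of every
$\beta_{x,u}$. For $\psi\in C^\infty_c(-\epsilon,\epsilon)$, apply (\ref{class}) to
the exact form $d(\chi\psi\,du)=-\psi\,du\wedge d\chi$. As $\psi$ is arbitrary, for
almost every $u$ we get
$$C_{j,u}(-d\chi)=-\tfrac12\,c_1(K^{-1})[S].$$
Along $S$, the tangent bundle of the 4-manifold is the sum of the trivial complex
line spanned by $\partial_u$ and the plane field $\ker\zeta\subset TY$. The latter is
the pull-back of $TS^2$ by the direction of the vector field. So $c_1(K^{-1})[S]$
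is twice the index of the zero. A positive zero has index $-1$, and hence
\begin{equation}\label{flux}
C_{j,u}(-d\chi)=\begin{cases}+1&\mbox{if $z$ is positive,}\\
-1&\mbox{if $z$ is negative.}\end{cases}
\end{equation}

Choose $u_j$ for which these properties hold and the inner integral in
(\ref{slice}) is at most $M/\epsilon$. Pass to a subsequence with
$(x_j,u_j)\to(x,u)$, and put $\beta'=\beta_{x,u}$. By the Federer-Fleming
compactness theorem, we may assume that the slices converge to a locally
integral cycle $\Gamma$ in the complement of the zeros of $\beta'$. On compact
subsets, their components normal to the field have mass $O(1/j)$. Thus $\Gamma$ is
tangent to the field of $\beta'$, and it is positively oriented.

In a flow box, a closed current tangent to the field is the product of an
interval with a measure on the cross-section. Integrality forces this measure to
be a locally finite sum of points. The support of $\Gamma$ is therefore a properly
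embedded union of orbits, each of which is periodic or runs from a zero to a
zero. There are only finitely many, because no non-constant orbit stays forever
in a small ball about a hyperbolic zero. Discard the periodic ones. By
(\ref{flux}), the others form a connecting chain for $\beta'$.
\end{proof}

A chain may use the one-dimensional invariant manifolds of the zeros. The next
result converts such orbits into separators.

\begin{prop}\label{glue}
Let $\beta\in\A_T$ have nondegenerate zeros, and let $\ell$ be an orbit from a zero
$z$ to a zero $z'$. Let $p$ be a positive zero which either equals $z$ or has a
transverse separator to $z$. Let $q$ be a negative zero which either equals $z'$ or
has a transverse separator from $z'$. Then there are forms arbitrarily close to
$\beta$ in $\A_T$ with a transverse separator from $p$ to $q$.
\end{prop}

\begin{proof}
Choose a small coordinate disk $D$ which meets $\ell$ once, transversally. Local
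invariant manifolds depend differentiably on the field. By following a point of
each to $D$, we obtain differentiable functions
$$a(\beta')\in D\cap W^u(z),\qquad a'(\beta')\in D\cap W^s(z')$$
of $\beta'$ near $\beta$, both equal to $\ell\cap D$ at $\beta$. In a flow box just
upstream of $D$, with time coordinate $\tau$, perturbations $d(h\,d\tau)$ produce
arbitrary infinitesimal translations and rotations of $D$ near $\ell$. So the
derivative of $a-a'$ maps the smooth closed forms onto $\R^2$, and by density it
maps $\A_T$ onto $\R^2$. Hence there are arbitrarily small 2-disks
$\Delta\subset\A_T$ about $\beta$ on which $a-a'$ is an embedding.

If $p=z$, set $b=a$. Otherwise $z$ is negative, $\ell$ is a branch of its unstable
manifold, and the fan of $p$ crosses the fan of $z$. Take a point of the fan of $p$
at a small distance $\eta$ from the separator, on the side whose orbits leave $z$
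along $\ell$, and follow it to $D$. This defines a continuous function
$b(\beta')\in D\cap W^u(p)$ on $\Delta$, which tends uniformly to $a$ as $\eta\to0$.
Define $b'(\beta')\in D\cap W^s(q)$ in the same way, with time reversed. For small
$\eta$, the map $b-b'$ has non-zero winding number on $\partial\Delta$, and so
vanishes somewhere. That gives a separator from $p$ to $q$.

Finally, repeat the first paragraph with this separator in place of $\ell$, and
adjoin to $a-a'$ the angle in $D$ between the two fans. The resulting map to $\R^3$
is a submersion. So a further small perturbation keeps $a=a'$ and makes the fans
transverse.
\end{proof}

\begin{thm}[Main Theorem]
The divergence-free fields whose zeros are nondegenerate and are joined in pairs
by transverse separators form a $C^1$-open set. This set is dense in every $\A_T$.
It is therefore dense in the $C^\infty$ topology, and in the analytic topology when
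the metric is real-analytic.
\end{thm}

\begin{proof}
Hyperbolic zeros and transverse intersections persist, which proves openness.
Let $\mathcal O\subset\A_T$ be non-empty and open. After shrinking it, we may assume
that its members have nondegenerate zeros, labeled continuously. Call $p$ and $q$
{\em adjacent} if there is a transverse separator from $p$ to $q$. By passing to a
neighborhood of a form with the greatest number of adjacent pairs, we may also
assume that adjacency is the same for all members of $\mathcal O$.

Suppose that the zeros cannot be matched in adjacent pairs. By Hall's marriage
theorem, there is a set $\mathcal P$ of positive zeros whose set $\mathcal Q$ of
neighbors is strictly smaller. Enlarge $\mathcal P$ to contain every positive zero
all of whose neighbors lie in $\mathcal Q$.

By Theorem \ref{chain}, some member of $\mathcal O$ has a connecting chain. The net
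number of its orbits leaving $\mathcal P\cup\mathcal Q$ is
$|\mathcal P|-|\mathcal Q|>0$. So one of them runs from a zero $z$ in this set to a
zero $z'$ outside it. Now $z$ is equal or adjacent to some $p\in\mathcal P$, while
$z'$ is equal or adjacent to some negative zero $q\notin\mathcal Q$. By Proposition
\ref{glue}, $p$ and $q$ are adjacent. This contradicts the definition of
$\mathcal Q$.
\end{proof}

When $Y$ has no first cohomology, the errors introduced by Propositions
\ref{pack} and \ref{runge} can be removed from the collar. This gives a
statement about a prescribed one-parameter family.

\begin{thm}\label{ae}
Suppose that $b_1(Y)=0$, and let $\beta\in\A_T$ have nondegenerate zeros. Then
$\beta_u=\sum e^{\lambda u}\beta^\lambda$ admits a connecting chain for almost every
sufficiently small $u$.
\end{thm}

\begin{proof}
Choose $r<T/3$ such that $\beta_u$ has nondegenerate zeros for $|u|\leq3r$, and let
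$\omega_*$ be the form (\ref{cyl}). By the compactness argument of Theorem
\ref{chain}, the levels which carry a chain of length at most a given bound form
a closed set. So if the theorem fails, there is a compact set $F\subset(-r,r)$ of
positive measure whose levels carry no chain.

Apply Proposition \ref{runge} with $I=[-3r,3r]$, and consider the forms $\omega+x$
for small $x\in V$. Choose diffeomorphisms $f_x$, close to the identity and smooth
in $x$, so that $\omega''_x=f_x^*(\omega+x)$ has the same zero arcs as $\omega_*$ on
$|u|\leq2r$. Since $H^2(Y,\R)=0$, we can write $\omega''_x-\omega_*=d\eta_x$ there,
with $\eta_x$ small. By the relative Poincar\'e lemma, we may take $\eta_x$ to
vanish to second order on the arcs. Set
$$\omega'_x=\omega''_x-d(\chi\eta_x),$$
where $\chi(u)$ is supported in $|u|<2r$ and equals $1$ near $|u|\leq r$. Then
$\omega'_x=\omega_*$ near $|u|\leq r$.

The correction is small and vanishes on the zero set of the transverse form
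$\omega''_x$. It therefore equals $L_x(\omega''_x)$ for a small bundle map
$L_x:\wedge^+\to\wedge^2$, smooth in $x$. The image of $1-L_x$ defines a conformal
structure for which $\omega'_x$ is self-dual and transverse. The conformal
structures making a given form self-dual, regarded as graphs over $\wedge^+$, form
a convex set. So we may arrange that the metric is the product one on $|u|\leq r$.
Moser's vector field for the linear path from $\omega''_x$ to $\omega'_x$ is
$O(\varrho)$, so its flow preserves the complement of the zero set. Thus
$\omega+x$ and $\omega'_x$ are symplectomorphic off their zero sets, smoothly in $x$.

Take $\delta$ small, put $\epsilon=\delta^3$, and choose $u_0\in F$ so that
$F'=F\cap[u_0-\epsilon,u_0+\epsilon]$ has positive measure. Transport the
symplectic balls of Proposition \ref{pack} to $\omega'_x$. We may assume that their
images have diameter less than $\epsilon/2$. Now shrink them concentrically, by
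positive factors smooth in $x$. A ball is left alone unless it lies in
$|u-u_0|\leq4\epsilon$. Those which meet $|u-u_0|\leq2\epsilon$ are made so small
that the levels meeting them have measure less than $|F'|/4$.

For each $x$, the affected balls have $\sum a_i(x)^2=O(\epsilon)$, and $a_i(x)$ is
comparable to $a_i(0)$. So $\sum a_i(0)a_i(x)$ drops by only $O(\delta^3)$, and
blowing up still gives an admissible family. Repeat the proof of Theorem
\ref{chain} on the collar $|u-u_0|\leq2\epsilon$, now taking $\Lambda=1$ near the
shrunken balls, and requiring $\Lambda=j$ only at distance at least $1/j$ from
them. For large $j$, we can choose a level $u_j\in F'$ at that distance from the
balls, at which the inner integral in (\ref{slice}) is at most $2M/|F'|$. The limit
is a connecting chain for some $\beta_u$ with $u\in F$, a contradiction.
\end{proof}

If $\beta$ is an eigenform, all the $\beta_u$ have the same orbits. We therefore
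conclude with a result on the Beltrami flows of hydrodynamics, or linear
force-free magnetic fields, which involves no perturbation.

\begin{cor}
Let $Y$ be a rational homology 3-sphere with any Riemannian metric, and let $v$ be
a solution of ${\rm curl}\,v=\lambda v$, for a constant $\lambda\neq0$, with
nondegenerate zeros. Then $v$ admits a connecting chain. In particular, the fan of
every zero contains a heteroclinic or homoclinic orbit.
\end{cor}

\end{document}
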